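# The measurable monadic theory of two successors is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the finite and infinite binary words, with the successors $x\mapsto 0x$ and $x\mapsto 1x$ and the coin-flipping measure. We prove that the monadic theory of this structure is decidable when set quantifiers range over all measurable sets and a predicate tests for probability zero. This is a probabilistic extension of Rabin's theorem with no restriction on quantifier alternation. The proof is an effective quantifier elimination, valid on the tree of any finitely branching ergodic system: every formula reduces to a question about a finite group. It also shows that measure and Baire category give the same theory, and it classifies ergodic automorphisms up to monadic equivalence.

## 1 Introduction

We prove an extension of Rabin's theorem [20] in which one can quantify over arbitrary measurable sets and ask whether they have probability zero.

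The structure consists of the finite and infinite binary words. Think of an infinite word $x$ as the record of all coin flips made so far, the latest first. The next flip leads to $0x$ or to $1x$. Thus $x$ has a line of ancestors above it and a binary tree of futures below it. A measurable set of words is a property of the past, such as a state of a controller that has been running forever. It labels the trees of futures in a stationary way. The logic, which we call *measurable* MSO, has:

- a) quantifiers over words and over measurable sets of words,
- b) the successors $x\mapsto 0x$ and $x\mapsto 1x$,
- c) a predicate saying that a set has probability zero.

The finite words form a definable copy of the binary tree, all of whose subsets are measurable. So the logic contains all of Rabin's theory. On infinite words, measurability is a real constraint. For example, almost every connected component is a tree and can be properly coloured with two colours, but no measurable colouring does this almost everywhere.

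The search for a probabilistic version of Rabin's theorem began with Michalewski and Mio [18], who added a quantifier over random branches. Bojańczyk [4] restricted the set quantifiers of that logic to thin sets, which have countable closure, and translated the resulting logic TMSO+zero into automata. Bojańczyk, Gimbert and Kelmendi [5] proved that these automata have decidable emptiness, and Fournier and Gimbert [9] extended this to a class of alternating automata. Without the restriction to thin sets the logic is undecidable [6, 2]. On $\omega$-words, adding any nonregular language with a neutral letter gives undecidability [7]. Without probability, the Borel monadic theory of the real order is decidable [17], while that of the binary tree with its branches is not [26].

In the undecidability results for trees, infinite words are attached below the tree, as its branches. Here they are attached above it, as pasts, and the prefix order is not available. Ergodic recurrence then makes unrestricted quantification over measurable sets tractable. We know of no earlier decidable extension of Rabin's theory in which sets of positive probability can be quantified freely.

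We prove the following.

- i) Measurable MSO is decidable (Theorem 1).
- ii) On every finitely branching ergodic system, quantifiers over measurable sets can be effectively eliminated, in favour of a test on a finite group (Theorem 6).
- iii) The true sentences stay the same when measure is replaced by Baire category (Theorem 18). The theory of an ergodic automorphism is determined by the roots of unity among its eigenvalues, and the common theory of all ergodic automorphisms is decidable (Theorem 19).

Formulas of TMSO+zero may be used as tests inside our logic (Proposition 20). This concerns stationary labellings, so it does not subsume the satisfiability result of [5] for arbitrary trees. Comparing probabilities leads to undecidability (Proposition 21).

The closest earlier result is by Grebík and Rozhoň [12]. They decide whether a locally checkable problem with inputs on oriented lines always has a measurable solution. That is a $\forall\exists$ question with local constraints, and their permutation obstructions anticipate our groups. We treat trees, all MSO conditions and all quantifier prefixes.

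Several ingredients come from elsewhere. Our groups are a semigroup form of the Mackey range of a cocycle [25]; a related construction is used for densities of regular languages in [1]. The shape of the elimination resembles Galois stratification in field arithmetic [10]. The cores of Section 4 adapt end components [8]. Interleaving a safe strategy with rare attempts to reach a target is familiar from [3, 5], and merging runs to remove their dependence on the remote past is familiar from random walks on coloured graphs [23].

Section 2 defines the logic and states i) and ii). Sections 3 and 4 develop the automata, Section 5 proves ii), and Section 6 deduces i). Section 7 contains the consequences. Four proofs are deferred to the appendix.

## 2 Measurable and stationary MSO

**Measurable MSO.** Equip $\{0,1\}^*\cup\{0,1\}^\omega$ with the completed coin-flipping measure, in which the finite words form a null set. First-order variables range over words and set variables over measurable sets. The atomic formulas are $x=y$, $y=0x$, $y=1x$, $x\in X$ and $\mathsf{zero}(X)$. The last one says that $X$ is null.

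**Theorem 1.** *It is decidable whether a sentence of measurable MSO is true.*

*Proof.* Lemma 16 turns the sentence into a Boolean combination of two kinds of sentences, stationary and classical. The first kind is decided by Theorem 6 together with Lemma 15, and the second by Lemma 17. ∎

**Systems.** Fix a finite set $D$ of directions. A *system* consists of:

- a complete atomless standard probability space $(\mathcal X,\mu)$;
- an ergodic measure-preserving map $T:\mathcal X\to\mathcal X$ that sends measurable sets to measurable sets and null sets to null sets;
- a measurable map $\mathrm{dir}:\mathcal X\to D$ such that $x\mapsto(Tx,\mathrm{dir}(x))$ is injective.

Points are called *nodes*, and $x$ is the child of $Tx$ in direction $\mathrm{dir}(x)$. We write $x<y$ when $x$ is a strict ancestor of $y$. An *orbit* is a connected component. A set is *positive* if it is measurable and not null.

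The main example is the *coin-flipping system*. Its nodes are the infinite binary words that are not ultimately periodic, $T$ deletes the first bit, and $\mathrm{dir}$ returns that bit. Any ergodic automorphism of an atomless standard probability space is a system with one direction.

The orbits that meet a given null set have null union. To *discard* a null set is to remove these orbits. We do this freely, countably many times, to turn "almost every node" into "every node". In particular we discard the periodic points, so each orbit is a tree without a root.

**Lemma 2.** *Let $A$ be positive.*

- *a) Almost every node has infinitely many ancestors in $A$ and a strict descendant in $A$.*
- *b) For every $n$, the set $A$ has a positive subset whose distinct nodes are at distance more than $n$.*

*Proof.* The claim on ancestors follows from the ergodic theorem. If the nodes without a strict descendant in $A$ formed a positive set, then almost every node of $A$ would have a strict ancestor in that set, which is absurd.

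For b), fix a countable algebra of measurable sets that separates points. Balls are finite, so each $x$ lies in a member of the algebra containing no other node of its ball of radius $n$. Some member serves a positive set of nodes of $A$. These nodes form the required subset. ∎

By a), we may assume that every node has a child. A *labelling* is a measurable map from $\mathcal X$ to a finite alphabet. We write $t_x$ for the labelled subtree rooted at $x$.

**Stationary formulas.** Let $\psi(X_1,\dots,X_n)$ be an ordinary MSO formula over the child relations. The *test* $[\psi]$ says that almost every orbit satisfies $\psi$. Inside $\psi$, quantifiers range over all subsets of the orbit. *Stationary formulas* are built from tests using Boolean connectives and quantifiers over measurable subsets of $\mathcal X$. A tuple of $n$ measurable sets is treated as a labelling by $\{0,1\}^n$.

**Measurable strategies.** Regular tree languages are universally measurable [11]. We need the following version with strategies, which is proved in the appendix.

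**Lemma 3.** *Fix a labelled system and a nondeterministic parity tree automaton. The set of pairs $(x,p)$ such that $t_x$ is accepted from state $p$ is measurable. After discarding a null set, one can measurably assign a transition to each such pair so that following the assignment from any of them gives an accepting run.*

In particular, $\{x:t_x\models\psi\}$ is measurable for every MSO formula $\psi$.

**Cocycles.** A *cocycle* with values in a finite semigroup $S$ is a measurable assignment of elements $c(x,y)\in S$ to the pairs $x<y$, such that
$$c(x,z)=c(x,y)\,c(y,z)\qquad\text{for }x<y<z.$$
We also use cocycles defined only on the pairs from a given positive set.

A *definable cocycle* is given by $S$ and by MSO formulas which, evaluated in $t_x$, specify the value of the edge from $x$ to each child. It yields a cocycle on every labelled system over the relevant alphabet.

**Lemma 4.** *Given finitely many MSO formulas, one can compute a definable cocycle $c$ with the following properties.*

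- *a) The value $c(x,y)$ effectively determines which of the formulas hold in $t_x$ with $y$ marked.*
- *b) If $\dots<x_2<x_1<x_0$ and $c(x_{n+1},x_n)=e$ for all $n$, then $e$ effectively determines which of the formulas hold in the orbit of $x_0$.*

This is the composition method [22, 13]. Take for $c(x,y)$ the pair of MSO types, of sufficient rank, of the context between $x$ and $y$ and of $t_y$. The product is $(\alpha,\beta)(\alpha',\beta')=(\alpha\alpha',\beta')$. All the tables involved are computable by Rabin's theorem.

**The groups of a cocycle.** Put
$$\mathrm{Val}_c(M)=\{c(x,y): x,y\in M,\ x<y\}.$$
A positive set $M$ is *homogeneous* for $c$ if all its positive subsets have the same value set. Every positive set has a homogeneous subset: take a positive subset with a minimal value set.

**Lemma 5.** *Let $M$ be homogeneous and let $V=\mathrm{Val}_c(M)$.*

- *a) For each $s\in V$, almost every $y\in M$ has an ancestor $x\in M$ with $c(x,y)=s$.*
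- *b) $V$ is a semigroup and $Vs=V$ for all $s\in V$.*
- *c) If $e\in V$ is idempotent, then $eV$ is a group with unit $e$, and $s\mapsto es$ is a homomorphism from $V$ onto it.*

*Proof.* The nodes of $M$ violating a) form a set whose value set omits $s$, so they form a null set. Applying a) twice shows that $V$ is a semigroup.

Given $s\in V$, choose $n$ such that the nodes $y\in M$ with $T^ny\in M$ and $c(T^ny,y)=s$ form a positive set. By Lemma 2, pass to a positive subset whose nodes are at distance more than $n$. Its value set is $V$ and is contained in $Vs$. This proves b).

By b), $se=s$ for all $s\in V$. So $s\mapsto es$ is a homomorphism and $eV$ is a monoid with unit $e$. For $h\in eV$ there is $s\in V$ with $sh=e$, and $es$ is a left inverse of $h$. Hence $eV$ is a group. ∎

Every group $eV$ obtained in this way is called *a group of $c$*. Each cocycle has at least one. We can now state the elimination theorem.

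**Theorem 6.** *From a stationary formula $\varphi$ one can compute a definable cocycle $c$ and a family $\mathcal H$ of subgroups of its semigroup with the following property. For every system, all measurable values of the free variables, and every group $H$ of $c$,*
$$\varphi\text{ holds}\iff H\in\mathcal H.$$

We then say that $(c,\mathcal H)$ *decides* $\varphi$.

**An example: two colours.** Let $c(x,y)\in\mathbb Z/2$ be the parity of the distance from $x$ to $y$. A measurable proper 2-colouring exists exactly when the group of $c$ is trivial. Indeed, a homogeneous subset of a colour class has only even distances. Conversely, given a positive set with only even distances, we colour each node by the parity of its distance to an ancestor in that set. In the coin-flipping system the group is $\mathbb Z/2$, by Lemma 15.

## 3 From formulas to dense automata

To eliminate a quantifier $\exists Y$ we need an automaton that guesses $Y$. An arbitrary parity automaton will not do. It might, for instance, count depth modulo 2, and then have no measurable run at all. This section constructs automata without that defect.

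**Definition 7.** A *dense automaton* consists of:

- a finite set $Q$ of states;
- a set of transitions, each giving a state and a letter for a node, the set of directions of its children, and a state for each child;
- a prefix-independent $\omega$-regular set $\mathrm{Acc}\subseteq Q^\omega$;
- a set $F\subseteq Q$ such that every sequence visiting $F$ infinitely often belongs to $\mathrm{Acc}$.

A run on a rooted tree is *accepting* if every branch is in $\mathrm{Acc}$ and every node has a descendant with state in $F$. There is no initial state. A *stationary run* on a labelled system is a measurable map $\rho:\mathcal X\to Q$ that restricts to an accepting run on almost every subtree.

The restriction of an accepting run to a subtree is again accepting.

**Lemma 8.** *Let $c$ be a definable cocycle over the alphabet $\Sigma\times\{0,1\}$, with values in $S$. One can compute a dense automaton over $\Sigma$, with maps $\mathrm{bit}:Q\to\{0,1\}$ and $\mathrm{val}:Q\to S$, such that on every $\Sigma$-labelled system:*

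- *a) if $\rho$ is a stationary run and $c$ is evaluated with the extra label $Y=\mathrm{bit}\circ\rho$, then $\mathrm{val}(\rho(y))=c(Ty,y)$ almost everywhere;*
- *b) every measurable $Y$ equals $\mathrm{bit}\circ\rho$ almost everywhere, for some stationary run $\rho$.*

*Proof.* Let $\mathcal B$ be a parity automaton over $\Sigma\times\{0,1\}\times S$ which checks that the $S$-label of each child of the root is the $c$-value of its edge. Throughout, a branch satisfies the parity condition when its largest recurring priority is even.

A *plan* is a partial map that assigns outgoing transitions to states of $\mathcal B$ and is defined on the initial state. Consider an infinite word of pairs (plan, direction). A *trace* is an infinite sequence of states of $\mathcal B$ that starts at some position of the word and then follows the plans in the given directions. Let $L$ be the set of words all of whose traces satisfy the parity condition. It is $\omega$-regular and prefix-independent. Let $\mathcal D$ be a deterministic parity automaton for $L$ with all states reachable. Then $\mathcal D$ accepts $L$ from each of its states.

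A state of our automaton consists of a bit, a value in $S$, a direction, a plan, an even priority $d$ of $\mathcal D$, and a nonempty set $I$ of states of $\mathcal D$ of priority at most $d$. The transitions enforce the following.

- Each child records its own direction, and $d$ is constant.
- The transitions in the plan fit the current letter, bit, value and set of children. They lead to states on which the plans of the children are defined.
- The set $I$ of a child is the image in $\mathcal D$ of the set $I$ of its parent, under the letter (plan of the parent, direction of the child).

Let $F$ be the set of states whose $I$ contains a state of priority $d$. Let $\mathrm{Acc}$ contain the sequences that visit $F$ infinitely often and those whose word of plans and directions is in $L$.

Suppose that a branch of a run visits $F$ infinitely often. Its sets $I$ are covered by the finitely many runs of $\mathcal D$ starting in the first one. One of those runs sees $d$ infinitely often and sees nothing larger. So the word of the branch is in $L$. Hence in an accepting run all branches have their words in $L$, and the plans give an accepting run of $\mathcal B$ on every subtree. This proves a).

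For b), take the values given by $c$ and the plans given by Lemma 3. Every branch then has its word in $L$. Let $I_n(x)$ be the set of states that $\mathcal D$ can reach, from any state, by reading the path from $T^nx$ to $x$. These sets are nonempty and decrease with $n$. Their limit $I(x)$ is measurable and obeys the transition rule.

Let $d$ be the largest priority that occurs in $I(x)$ for a positive set of nodes $x$, and discard the nodes where a larger one occurs. By Lemma 2, every node has a descendant whose set contains priority $d$. So on some branch this happens infinitely often. As above, some run of $\mathcal D$ on that branch has largest recurring priority $d$. The word of the branch is in $L$, so $d$ is even. We have defined a stationary run. ∎

**Default runs.** A *position* is a pair (node, state). For a set $E$ of positions, $\mathrm{Win}(E)$ is the set of positions from which some accepting run uses only positions of $E$. Note that $\mathrm{Win}(\mathrm{Win}(E))=\mathrm{Win}(E)$. If $E$ is measurable, so is $\mathrm{Win}(E)$, by Lemma 3.

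**Lemma 9.** *Let $E$ be measurable with $\mathrm{Win}(E)=E$. One can measurably choose an accepting run inside $E$ from each position of $E$, called its* default run, *with the following property. For almost every node $v$, the default runs that start at or above $v$ have only finitely many restrictions to $t_v$.*

*Proof.* Add $E$ to the labelling. Take a parity automaton that guesses a run of the dense automaton and checks that it is accepting and stays in $E$. Apply Lemma 3 to it. The guessed run on $t_v$ depends only on the state of the parity automaton at $v$. ∎

## 4 Stationary runs have definable cores

A stationary run need not be definable from the input. We show that it lies in a set of positions which is definable from any one of its positions. This set will be used to steer other runs.

An *$E$-path* is a sequence of positions along a downward path, in which each step belongs to a transition that has all its positions in $E$. This includes the positions at children off the path. Let $\mathrm{Reach}_E(x,p;w)$ be the set of states $r$ such that some $E$-path, possibly of length zero, leads from $(x,p)$ to $(w,r)$.

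For $x\le v\le w$, we say that $(v,p)$ *catches up with* $(x,q)$ at $w$ if
$$\mathrm{Reach}_E(v,p;w)\supseteq\mathrm{Reach}_E(x,q;w).$$
It then does so at every descendant of $w$ too.

In a rooted tree $t$, let $\mathrm{Catch}_q(E)$ be the set of positions of $E$ that catch up with $(\text{root},q)$ at some node. Define
$$C_0=\mathrm{Win}(\text{all positions}),\qquad C_{i+1}=\mathrm{Win}(\mathrm{Catch}_q(C_i)),\qquad \mathrm{Core}(t,q)=C_{|Q|}.$$
The core is effectively MSO-definable in $t$, and it is fixed by $\mathrm{Win}$.

**Lemma 10.** *Let $\rho$ be a stationary run. There is a set $E$ of positions, containing the graph of $\rho$, such that for almost every $x$ the restriction of $E$ to $t_x$ equals $\mathrm{Core}(t_x,\rho(x))$ and is fixed by $\mathrm{Catch}_{\rho(x)}$.*

*Proof.* We define measurable sets of positions on the whole system, all containing the graph of $\rho$. Let $E_0=\mathrm{Win}(\text{all positions})$. Let $R_i$ be the set of positions of $E_i$ with an $E_i$-path to the graph of $\rho$, and put $E_{i+1}=\mathrm{Win}(R_i)$.

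We claim that on almost every $t_x$ the set $R_i$ coincides with $\mathrm{Catch}_{\rho(x)}(E_i)$. A position that catches up with $(x,\rho(x))$ at $w$ reaches $(w,\rho(w))$, so it is in $R_i$.

For the converse, consider the sets
$$\mathrm{Reach}_{E_i}(T^mw,\rho(T^mw);w).$$
They increase with $m$, because an $E_i$-path may begin by following $\rho$. So they are constant from some index $m(w)$ on. Choose $m_0$ such that $\{w:m(w)\le m_0\}$ is positive. Suppose that a position in $t_x$ reaches $(u,\rho(u))$. By Lemma 2 there is a node $w$ with $m(w)\le m_0$ at depth at least $m_0$ below $u$. Then $(u,\rho(u))$ and $(x,\rho(x))$ reach the same states at $w$. Thus the position catches up, and the claim follows. By induction, $E_i$ restricts to the set $C_i$ of the definition of $\mathrm{Core}(t_x,\rho(x))$.

Let $B_i$ be the set of nodes that carry a position of $E_i\setminus R_i$. Such a position has a transition inside $E_i$, and none of its targets is in $R_i$. So $B_i$ is closed under taking children. By Lemma 2 it is null or conull.

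If $B_i$ is conull, then $E_{i+1}$ has fewer states than $E_i$ at almost every node. Every node keeps at least one state, so $B_i$ is null for some $i<|Q|$. From that index on, $E_j=R_j=E_i$ almost everywhere. Take $E=E_{|Q|}$. ∎

## 5 Measurable quantifiers can be eliminated

We prove Theorem 6 by induction on the formula. One more tool is needed. Its proof, in the appendix, is a Baire category argument in the style of [15].

**Lemma 11.** *Let $\pi:K\to G$ be a surjective homomorphism of finite groups. Let $a$ be a $G$-valued cocycle on a positive set $P$ that takes every value on every positive subset. Then there is a $K$-valued cocycle $\kappa$ on $P$ with $\pi\circ\kappa=a$ that also takes every value on every positive subset.*

**Tests and Boolean connectives.**

**Lemma 12.** *Theorem 6 holds for tests, and its conclusion is preserved by Boolean connectives.*

*Proof.* For $[\psi]$, take the cocycle of Lemma 4. Let $H=eV$ be a group of it, coming from a homogeneous set $M$. By Lemma 5a, almost every orbit contains an infinite chain of nodes of $M$, each an ancestor of the previous one, with consecutive values $e$. By Lemma 4b, the unit $e$ of $H$ determines the truth of $\psi$ on almost every orbit.

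For negation, complement $\mathcal H$. For conjunction, take the product of the two cocycles. A homogeneous set for the product is homogeneous for each factor. So a group of the product projects onto a group of each factor. ∎

**The criterion for a quantifier.** Suppose that $(c,\mathcal H)$ decides $\varphi(\bar X,Y)$, and let $S$ be the semigroup of $c$. Take the automaton of Lemma 8 and give its states one more component $\mathrm{set}(q)\subseteq S$. Whenever a transition leads from $q$ to a child state $q'$, we require
$$\mathrm{set}(q')=\mathrm{set}(q)\cdot\mathrm{val}(q').$$
Acceptance ignores this component. From now on, cores refer to this extended automaton. The *value* of a path with states $q_0,\dots,q_m$ is $\mathrm{val}(q_1)\cdots\mathrm{val}(q_m)$.

For $x<y$ and a state $q$, let $\Lambda_q(x,y)$ be the set of $s\in S$ for which the following hold, with $E=\mathrm{Core}(t_x,q)$:

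1. $\mathrm{Catch}_q(E)=E$;
2. the restriction of $E$ to $t_y$ is $\mathrm{Core}(t_y,q)$;
3. some $E$-path of value $s$ leads from $(x,q)$ to $(y,q)$.

These are MSO properties of $t_x$ with $y$ marked, where only $\bar X$ is used as the labelling. By Lemma 4a we can compute a definable cocycle $g$ such that $g(x,y)$ determines all the sets $\Lambda_q(x,y)$. Write $\Lambda_q(\gamma)$ for the set determined by $\gamma$.

Call a subgroup $G$ of the semigroup of $g$ *good* if there are $H\in\mathcal H$ and a state $q$ with $\mathrm{set}(q)=H$ such that
$$K=\{(\gamma,\eta)\in G\times H:\eta\in\Lambda_q(\gamma)\}$$
projects onto both $G$ and $H$. The family of good groups is computable. The next two lemmas show that, together with $g$, it decides $\exists Y\,\varphi$. This will complete the proof of Theorem 6.

In both lemmas we fix a system labelled by $\bar X$, a set $M$ homogeneous for $g$, an idempotent $f\in\mathrm{Val}_g(M)$, and the group $G=f\,\mathrm{Val}_g(M)$.

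**Lemma 13.** *If $\exists Y\,\varphi$ holds, then $G$ is good.*

*Proof.* Fix a witness $Y$. Let $M_1\subseteq M$ be homogeneous for the product cocycle $(g,c)$, with value set $W$. The first projection of $W$ is $\mathrm{Val}_g(M)$. Taking an idempotent power of an element over $f$, we get an idempotent $(f,e)\in W$.

The group $K_0=(f,e)W$ is contained in $W$. It projects onto $G$ and onto $H=e\,\mathrm{Val}_c(M_1)$. The latter is a group of $c$, so $H\in\mathcal H$.

Take a stationary run for $Y$ from Lemma 8. Define its extra component at a node $z$ to be $H\cdot c(x,z)$, where $x\in M_1$ is any strict ancestor of $z$. The choice of $x$ is irrelevant, since $H\,c(x,x')=He\,c(x,x')=H$ for $x<x'$ in $M_1$. We obtain a stationary run $\rho$ of the extended automaton, whose extra component is $H$ on $M_1$.

Let $M_2\subseteq M_1$ be a positive set on which $\rho$ has a constant state $q$. By Lemma 10, $c(x,y)\in\Lambda_q(x,y)$ for all $x<y$ in $M_2$; the required path is supplied by $\rho$. The value set of $M_2$ is $W$. Hence $K\supseteq K_0$, and $G$ is good. ∎

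**Lemma 14.** *If $G$ is good, then $\exists Y\,\varphi$ holds.*

*Proof.* Fix $H$, $q$ and $K$ as in the definition, and let $e$ be the unit of $H$. We construct a stationary run for which $H$ is a group of $c$. Discard a null set so that Lemma 5a holds at every node of $M$. Since $K$ projects onto $G$, conditions 1 and 2 hold for every pair $x<y$ with $g(x,y)\in G$.

*Step 1: the cores fit together.* Let $x<y$ be in $M$. Choose $x_0\in M$ above $x$ with $g(x_0,x)=f$. Then $g(x_0,y)=f\,g(x,y)\in G$. By condition 2, both $\mathrm{Core}(t_x,q)$ and $\mathrm{Core}(t_y,q)$ are restrictions of $\mathrm{Core}(t_{x_0},q)$.

Consequently, there is one set $E$ of positions that restricts to $\mathrm{Core}(t_x,q)$ for every $x\in M$. It is measurable and $\mathrm{Win}(E)=E$. Fix default runs for $E$ by Lemma 9.

*Step 2: values of paths.* For $\gamma,\gamma'\in G$ there are $x<y<z$ in $M$ with $g(x,y)=\gamma$ and $g(y,z)=\gamma'$. Concatenating $E$-paths shows that $K$ is closed under products. So $K$ is a subgroup of $G\times H$, and $(f,e)\in K$. We also have:

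> $(\ast)$ If $x<y$ are in $M$ and an $E$-path of value $s$ leads from $(x,q)$ to $(y,q)$, then $(f\,g(x,y),\,es)\in K$.

Indeed, the extra component gives $Hs=H$, so $es\in H$. Choose $x_0\in M$ above $x$ with $g(x_0,x)=f$, and prefix the path by an $E$-path of value $e$ from $(x_0,q)$. This shows that $es\in\Lambda_q(f\,g(x,y))$.

*Step 3: guards and funnels.* Call $v<u$ a *guard* if every default run starting at or above $v$ visits $F$ on the segment from $v$ to $u$. Every node $v$ begins a guard. There are only finitely many runs on $t_v$ to consider, and in each of them every node has a descendant in $F$. So we can extend the segment to serve them one after another.

Call $u<w$ a *funnel* if, for every $x\in M$ below $w$, every position of $E$ at $u$ has an $E$-path to $(x,q)$. Every node $u$ begins a funnel. To see this, choose $x_0<x_1<u$ with $x_0,x_1\in M$ and $g(x_0,x_1)=f$. For every $x\in M$ below $u$ we have $g(x_0,x)\in G$, so $(x_0,q)$ reaches $(x,q)$. It therefore suffices to find one node $w$ at which all positions of $E$ at $u$ have caught up with $(x_0,q)$.

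Treat these positions one after another. The next position has an $E$-path to the node found so far, because $E=\mathrm{Win}(E)$. The end of that path catches up with $(x_0,q)$ at some descendant, by condition 1. The positions treated earlier remain caught up there.

*Step 4: bridges.* A *bridge* is a segment with marked nodes
$$v<u<w<x<y<z,$$
where $(v,u)$ is a guard, $(u,w)$ is a funnel, $x,y,z\in M$, and $g(x,y)=g(y,z)=f$.

The nodes $w$ that end a guard followed by a funnel form a measurable set meeting every orbit. This set is therefore positive. By Lemmas 2 and 5a, almost every $z\in M$ ends a bridge.

Choose a positive set of such nodes $z$ for which the distances between the marked nodes are the same. Thin it out by Lemma 2b so that the bridges are pairwise disjoint. From now on we use only these bridges.

Let $P\subseteq M$ be the positive set of their nodes $y$. For $y\in P$, let $y^-$ be its nearest strict ancestor in $P$. By disjointness, $y^-$ lies strictly above the whole bridge of $y$.

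By Lemma 5c, $(y,y')\mapsto f\,g(y,y')$ is a $G$-valued cocycle on $P$. It takes every value on every positive subset. Lift it to a $K$-valued cocycle $\kappa$ by Lemma 11, and let $\kappa_2$ be the second coordinate of $\kappa$.

*Step 5: the run.* Put $\rho=q$ on $P$. From each node of $P$ we define $\rho$ downwards, as far as the next nodes of $P$, by three rules. They prescribe an $E$-path on the part of each bridge from $u$ to $z$, and use default runs elsewhere.

- a) From $y\in P$, follow an $E$-path of value $e$ to $(z,q)$, where $z$ ends the bridge of $y$. Such a path exists because $(f,e)\in K$.
- b) At $z$, and at every child that hangs off a prescribed path, start the default run of the position reached.
- c) When a default run arrives at the node $u$ of a bridge, abandon it below $u$. Use the funnel to follow an $E$-path to $(x,q)$. Then follow an $E$-path to $(y,q)$, chosen as follows.

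In rule c), let $s$ be the value of the path already constructed from $(y^-,q)$ to $(x,q)$. By $(\ast)$, the pair $(f\,g(y^-,x),es)$ is in $K$. Its first coordinate equals that of $\kappa(y^-,y)$, because $g(x,y)=f$ is the unit of $G$. Therefore
$$\eta=(es)^{-1}\kappa_2(y^-,y)$$
satisfies $(f,\eta)\in K$. So there is an $E$-path of value $\eta$ from $(x,q)$ to $(y,q)$, and this is the one we follow. The complete path from $y^-$ to $y$ has value $s\eta$, and
$$e\,s\eta=\kappa_2(y^-,y).\tag{$\ast\ast$}$$

The construction arrives at every node of $P$ in state $q$, so the pieces agree. Every node is at finite distance below a node of $P$. Each choice of a path is among finitely many measurable alternatives, and we take the first available one. Thus $\rho$ is a measurable run.

*Step 6: the run is accepting.* Since bridges are disjoint, on each guard $\rho$ follows a single default run, started at or above $v$. So it visits $F$ there. Every node has a guard below it, by Lemma 2, and hence a descendant with state in $F$.

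A branch that passes through the nodes $u$ of infinitely many bridges traverses infinitely many guards. It visits $F$ infinitely often and is in $\mathrm{Acc}$. Any other branch eventually follows one default run, and is in $\mathrm{Acc}$ by prefix independence.

*Step 7: the group of the run.* Let $Y=\mathrm{bit}\circ\rho$. By Lemma 8a, values of paths in $\rho$ are values of $c$. Multiplying instances of $(\ast\ast)$, and using $he=h$ for $h\in H$, we get
$$e\,c(y,y')=\kappa_2(y,y')\qquad\text{for all }y<y'\text{ in }P.$$
Let $P'\subseteq P$ be homogeneous for $c$, with value set $V$. By the choice of $\kappa$, we have $eV=H$.

It remains to check that $e\in V$. Take $y\in P'$, and take $y'\in P'$ strictly below the end $z$ of the bridge of $y$. By rule a),
$$c(y,y')=e\,c(z,y')=e\,c(y,y')\in H.$$
The semigroup $V$ thus meets the finite group $H$, and so contains its unit. Hence $H$ is a group of $c$. Since $H\in\mathcal H$, the set $Y$ satisfies $\varphi$. ∎

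## 6 The theory of two successors is decidable

**Stationary sentences.** By Theorem 6, to decide a stationary sentence in a given system it suffices to compute one group of a definable cocycle.

**Lemma 15.** *Given a definable cocycle on the unlabelled coin-flipping system, one can compute a group of it. In particular, the stationary theory of this system is decidable.*

*Proof.* Write $x\cdot u$ for the descendant of $x$ reached by the sequence of directions $u$. All subtrees are full binary trees. So $c(x,x\cdot u)=h(u)$ for a morphism $h$ on $\{0,1\}^+$, which is computable by Rabin's theorem.

Let $S$ be the image of $h$, and let $e=h(w)$ be an idempotent in the minimal ideal of $S$. Then $eSe$ is a group. We show that it is a group of $c$.

Let $A$ be a homogeneous subset of the cylinder $\mathcal X\cdot w$, with value set $V$. Take $x\in A$ and $y\in A$ at depth at least $|w|$ below $x\cdot w$. The path from $x$ to $y$ begins and ends with $w$. So $V$ meets $eSe$, and therefore $e\in V$. By Lemma 5c, $eV=eVe\subseteq eSe$.

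For the converse, let $u_1,\dots,u_m$ be words of length at most $\ell$ whose images exhaust $S$. By the Lebesgue density theorem, there is a nonempty word $v$ such that the complement of $A$ has relative measure less than $2^{-\ell}/m$ in $\mathcal X\cdot v$. For each $j$, the nodes $z$ with $z\cdot u_jv\notin A$ then have measure less than $1/m$.

Hence some node $z$ has $z\cdot u_jv\in A$ for all $j$, and also has a strict ancestor $x\in A$. With $\alpha=c(x,z)$ and $\beta=h(v)$, we get $V\supseteq\alpha S\beta$. Thus
$$eVe\supseteq(e\alpha e)(eSe)(e\beta e)=eSe.\qquad∎$$

**Points and null sets.** Measurable MSO also sees individual words, and what happens on null sets. Call a formula *classical* if it does not use $\mathsf{zero}$ and its quantifiers are interpreted over all sets of words. The word *orbit* now means any connected component of $\{0,1\}^*\cup\{0,1\}^\omega$.

We use the composition theorem for disjoint unions [22, 13]. From a classical formula $\beta$ one can compute a number $n_0$ and finitely many formulas, called *types*, exactly one of which holds in each orbit. The truth of $\beta$ is a computable function of the numbers of orbits of each type, counted up to $n_0$.

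**Lemma 16.** *Every formula of measurable MSO is effectively equivalent, for measurable parameters, to a Boolean combination of classical formulas and of stationary formulas evaluated in the coin-flipping system.*

*Proof.* Replace first-order variables by singletons. The formula $\mathsf{zero}(X)$ is the test $[X=\emptyset]$, and the other atomic formulas are classical.

For the induction step it suffices to treat $\exists Y(\alpha\wedge\beta)$, where $\alpha$ is stationary and $\beta$ is classical. Take the types and the number $n_0$ of $\beta$. We claim that the formula holds if and only if, for some type $\tau$:

- a) some measurable $Y_1$ satisfies $\alpha\wedge[\tau]$, and
- b) some arbitrary set $Y_2$ satisfies $\beta$ and gives type $\tau$ to at least $n_0$ orbits.

Condition a) is stationary. Condition b) is classical, since orbits are MSO-definable.

For measurable sets, almost all orbits have the same type, by the proof of Lemma 12. So a measurable witness $Y$ serves as both $Y_1$ and $Y_2$.

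Conversely, let $Z$ be a null union of orbits containing every orbit whose type under $Y_1$ is not $\tau$. For each type, add to $Z$ either $n_0$ orbits having that type under $Y_2$, or all of them if there are fewer. Let $Y$ agree with $Y_2$ on $Z$ and with $Y_1$ elsewhere. Then $Y$ is measurable and satisfies $\alpha$, because it differs from $Y_1$ on a null set. It has the same truncated counts as $Y_2$, so it satisfies $\beta$. ∎

**Lemma 17.** *It is decidable whether a classical sentence is true.*

The proof, in the appendix, counts the orbits of each type. This completes the proof of Theorem 1.

## 7 Consequences and limits

**Measure and category.** For labellings of a single rooted tree the two notions disagree, as the "dense but not very dense" language of [5] shows. In our structure they agree on every sentence.

**Theorem 18.** *A sentence of measurable MSO is true if and only if it is true when sets range over those whose infinite words form a set with the Baire property, and $\mathsf{zero}(X)$ means that the infinite words of $X$ form a meagre set.*

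The appendix checks that the same decision procedure is correct for both interpretations.

**Automorphisms.** For an invertible system, let $\mathrm{Per}(T)$ be the set of $k\ge1$ for which some measurable map to $\mathbb Z/k$ increases by one along almost every edge. Equivalently, $e^{2\pi i/k}$ is an eigenvalue of $T$. The next theorem is a measurable counterpart of Büchi's theorem. It applies in particular to the first-order theory of the measure algebra, viewed as a Boolean algebra with the automorphism $T$.

**Theorem 19.** *Consider ergodic automorphisms of atomless standard probability spaces, as systems with one direction.*

- *a) Two of them satisfy the same stationary sentences if and only if they have the same set $\mathrm{Per}$.*
- *b) The stationary theory of $T$ is decidable if and only if $\mathrm{Per}(T)$ is decidable.*
- *c) It is decidable whether a stationary sentence holds for all of them.*

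*Proof.* The statement $k\in\mathrm{Per}(T)$ is a stationary sentence, computable from $k$.

On an unlabelled line, a definable cocycle has the form $c(T^ny,y)=s^n$ for a computable element $s$. The powers of $s$ contain one idempotent $e$ and one maximal subgroup, which is generated by $es$. Let $m$ be its order. The group given by a homogeneous set $M$ is generated by $es^k$, where $k$ is the greatest common divisor of $m$ and the distances within $M$.

Distance from an ancestor in $M$, taken modulo $k$, shows that $k\in\mathrm{Per}(T)$. Conversely, suppose that $k'\in\mathrm{Per}(T)$ divides $m$. The corresponding map is constant on a positive subset of $M$, which has the same value set, so $k'$ divides $k$. Thus $k$ is the largest divisor of $m$ in $\mathrm{Per}(T)$, and Theorem 6 gives a) and b).

Every divisor $k$ of $m$ occurs: take the product of a cycle of length $k$ with an irrational rotation. This gives c). ∎

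For example, all irrational rotations and all two-sided Bernoulli shifts have the same decidable stationary theory.

**The branch quantifier.** In TMSO+zero, quantified sets of nodes have countable topological closure, and one can say that a definable set of branches has probability zero.

**Proposition 20.** *From a formula $\psi$ of TMSO+zero one can compute an MSO formula that agrees with $\psi$ on almost every subtree of every labelled coin-flipping system. Hence tests "almost every subtree satisfies $\psi$" can be added to measurable MSO without losing decidability.*

*Proof.* Thinness is MSO-definable. By induction, it suffices to eliminate the probabilistic quantifier in front of an MSO formula $\chi(\pi)$, simultaneously for all values of its thin parameters.

By composition, $\chi$ is evaluated by a deterministic Muller automaton running along the branch $\pi$. It reads the directions and the MSO types of the subtrees at the nodes it visits. So it assigns a state to every node. Let $J(v)$ be the set of states at the descendants of $v$. Call $v$ *settled* if $J$ is constant on the subtree of $v$. Every node has a settled descendant.

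We claim that almost every branch visits a settled node $v$ and sees exactly the states $J(v)$ infinitely often. Then $\chi$ has probability zero if and only if no settled node has an accepting set $J(v)$, which is an MSO property.

Almost every branch enters a subtree that avoids the thin parameters. So it suffices to prove the claim for empty parameters and an arbitrary starting state. Every node $v$ begins a segment on which the automaton, from each starting state, reaches a settled node and then sees all the states below that node. To build it, treat the starting states one after another. For some $n$, the nodes that begin such a segment of length at most $n$ form a positive set $A$.

A random walk down from a random node is driven by the inverse of the two-sided Bernoulli shift. So it almost surely visits $A$ infinitely often. At each visit it follows the segment with probability at least $2^{-n}$. It therefore traverses infinitely many such segments almost surely. By Fubini's theorem, the claim holds in almost every subtree. ∎

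**Comparing probabilities.** The logic cannot be made quantitative in the obvious way.

**Proposition 21.** *Measurable MSO extended with the predicate $\mu(X)=\mu(Y)$ is undecidable.*

*Proof.* Let $B$ be the set of words beginning with $1$. A *ray* is a set $\{0^nx:n\ge0\}$ with $x\in B$. A *cut* is a measurable set $Z$ consisting of one point $0^{h(x)}x$ from each ray. For $A\subseteq B$, let $Z_A$ be the part of $Z$ on the rays starting in $A$. These notions are definable, and $\mu(Z_A)=\int_A2^{-h}\,d\mu$.

The height $h$ is constant almost everywhere if and only if $\mu(A)=\mu(A')$ always implies $\mu(Z_A)=\mu(Z_{A'})$. Let the cut $Z^n$ of constant height $n$, taken up to null sets, represent the number $n$. These cuts are disjoint, so measurable sets represent arbitrary sets of numbers.

Finally, $k=m+n$ if and only if some $A\subseteq B$ has $\mu(A)=\mu(Z^m)$ and $\mu(Z^n_A)=\mu(Z^k)$. We have interpreted the monadic theory of $(\mathbb N,+)$, which is undecidable [21]. ∎

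## Conclusion

Rabin's theorem extends to infinite words with a probability-zero predicate and free quantification over measurable sets, when those words are read as pasts. The only information that a stationary formula needs beyond ordinary MSO is a finite group.

The procedure is nonelementary, as it must be for any extension of Rabin's theory. The complexity of fragments, such as the existence of a stationary run of a given automaton, remains to be determined. We also leave open the theory with Borel quantifiers, where exceptional sets can no longer be discarded.

## Appendix

### Proof of Lemma 3

We follow Zielonka's induction [24], with maximal measure in place of transfinite iteration.

Complete the automaton with a rejecting sink, and consider the acceptance games of all subtrees at once. The vertices form finitely many copies of $\mathcal X$, and each move stays at a node or goes to a child. Branching is finite, so the attractor of a measurable set is measurable and has a measurable positional strategy.

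A *dominion* of a player is a measurable set of vertices, with a measurable positional strategy that keeps the play inside it and wins. A countable union of dominions of one player is a dominion. Indeed, play the strategy of the first one containing the current vertex; its index can decrease only finitely often.

We show that every measurable subgame splits into a dominion for each player, after discarding a null set. We use induction on the number of priorities, starting from the empty game.

Let the largest priority favour player I. Choose a dominion $U$ of player II of maximal measure, and replace it by its attractor for II, which is again a dominion. Its complement $U'$ is a subgame that II cannot leave.

Remove from $U'$ the attractor for I, computed in $U'$, of the vertices of largest priority. What remains is a subgame with fewer priorities. By induction it splits into dominions $W_{\mathrm I}$ and $W_{\mathrm{II}}$. The union $U\cup W_{\mathrm{II}}$ is a dominion of II in the original subgame. So $W_{\mathrm{II}}$ is null, and we discard it.

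On $U'$, player I now combines the attractor strategy with the strategy on $W_{\mathrm I}$, and at vertices of largest priority makes any measurable choice staying in $U'$. A play either sees the largest priority infinitely often or eventually stays in $W_{\mathrm I}$. So $U'$ is a dominion of I.

The lemma follows, since the measure is complete. ∎

### Proof of Lemma 11

Let $\nu$ be the normalised measure on $P$, and let $R:P\to P$ send a node to its nearest strict ancestor in $P$. This first-return map is ergodic, preserves $\nu$, and has no periodic points.

A lift $\kappa$ is specified by a measurable function $k:P\to K$ with $\pi(k(y))=a(Ry,y)$, through
$$\kappa(R^ny,y)=k(R^{n-1}y)\cdots k(Ry)\,k(y).$$
These functions, taken modulo null sets, form a nonempty complete metric space for the distance $\nu(k\ne k')$.

Let $A\subseteq P$ be positive, and let $K'$ be a proper subgroup of $K$ with $\pi(K')=G$. Let $U(A,K')$ be the set of lifts such that, for some $n$,
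$$\nu\{y\in A\cap R^{-n}A:\kappa(R^ny,y)\notin K'\}>\nu(A)^2/8.$$
This set is open. We show that it is dense.

Fix a lift $k$ and a positive set $B\subseteq P$ of arbitrarily small measure. By the mean ergodic theorem, $\nu(A\cap R^{-n}A)>\nu(A)^2/2$ for infinitely many $n$. Choose such an $n$ so large that the nodes $y$ with none of $y,\dots,R^{n-1}y$ in $B$ have measure less than $\nu(A)^2/8$.

Enumerate a countable algebra of measurable sets separating points. Colour each $y$ by the first set that contains $y$ and none of $Ry,\dots,R^ny$. Then $y,\dots,R^{n-1}y$ always have distinct colours.

For each colour, choose an independent uniform element of $N=\ker\pi$. On $B$, multiply $k(y)$ by the element chosen for the colour of $y$. If one of $y,\dots,R^{n-1}y$ is in $B$, the new value $\kappa(R^ny,y)$ is uniform on a coset of $N$. The subgroup $K'$ contains at most half of each such coset.

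The expected measure of the displayed set is therefore at least $3\nu(A)^2/16$. Some outcome lies in $U(A,K')$, and it differs from $k$ only on $B$. This proves density.

By Baire's theorem, choose a lift lying in $U(A,K')$ for all $K'$ and for all $A$ in a countable dense family of positive sets. Suppose that it misses a value on some positive set $A_0$. We may take $A_0$ homogeneous. By Lemma 5b its value set is a subgroup $K'$, which is proper and projects onto $G$.

Choose $A$ in the family with $\nu(A\triangle A_0)<\nu(A)^2/16$. Since $R$ preserves $\nu$, the displayed set contains a node of $A_0\cap R^{-n}A_0$. This gives a value outside $K'$ on $A_0$, a contradiction. ∎

### Proof of Lemma 17

By composition, it suffices to count the orbits satisfying a given sentence $\tau$, up to a given threshold. There are three kinds of orbits.

*The finite words* form one orbit, to which Rabin's theorem applies.

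*Orbits of words that are not ultimately periodic.* For $w\in\{0,1\}^\omega$, let $U(w)$ be the tree with an infinite upward path whose directions spell $w$, and with full binary trees at all the remaining children. If $w$ is not ultimately periodic, this is its orbit.

By composition, $\{w:U(w)\models\tau\}$ is effectively $\omega$-regular. One can decide whether it is countable, and if it is, then all its words are ultimately periodic [19]. In that case no orbit of this kind satisfies $\tau$. Otherwise infinitely many do, since orbits are countable.

*Orbits of ultimately periodic words.* These correspond to the conjugacy classes of primitive finite words. For a nonempty finite word $w$, let $O(w)$ be a cycle whose directions spell $w$, with full binary trees at the remaining children. For primitive $w$ this is the orbit of $w^\omega$.

The language $L=\{w:O(w)\models\tau\}$ is effectively regular. We must count its primitive words up to conjugacy; the following argument is close to [14]. Let $L$ be recognised by an automaton with $n$ states. Decide whether every word of $L$ is a power of a word of length at most $n$. If so, count directly.

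Otherwise, take a counterexample and write it as $xyz$, with $0<|y|\le n$ and $xy^*z\subseteq L$. The words $y$ and $u=zx$ do not commute, for otherwise $xyz$ would be a power of a word of length at most $n$.

Suppose that $y^mu=v^j$ with $j\ge2$ and $m$ large. Then $y^\omega$ and $v^\omega$ share a prefix of length at least $|y|+|v|$. By the theorem of Fine and Wilf [16], $y$ and $v$ are powers of one word, and hence so is $u$. This is a contradiction. So $y^mu$, and its conjugate $xy^mz$, are primitive for all large $m$. Infinitely many orbits then satisfy $\tau$. ∎

### Proof of Theorem 18

In the coin-flipping system, read "measurable" as "having the Baire property" and "null" as "meagre". The shift and the two successors preserve both notions. The proof of Theorem 1 uses more than the formal properties of a $\sigma$-algebra and a $\sigma$-ideal in only four places.

*Lemma 2a.* A nonmeagre set with the Baire property is comeagre in a cylinder, and comeagre many words contain the defining word of that cylinder infinitely often.

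*Lemma 3.* The algebra of sets with the Baire property modulo meagre sets satisfies the countable chain condition. So some countable union of dominions of II contains every dominion of II up to a meagre set. Use it in place of a dominion of maximal measure.

*Lemma 15.* Choose $v$ so that $A$ is comeagre in $\mathcal X\cdot v$. Then comeagre many nodes $z$ have $z\cdot u_jv\in A$ for all $j$.

*Lemma 11.* After discarding a meagre set, $P$ is relatively clopen, $R$ is continuous, and $y\mapsto a(Ry,y)$ is locally constant. Enumerate the pairs $(A,K')$, where $A$ is a nonempty basic open subset of $P$ and $K'$ is a proper subgroup projecting onto $G$. We define $k$ in stages, as a locally constant function on increasing proper clopen subsets of $P$.

At the stage for $(A,K')$, let $B$ be the nonempty clopen set on which $k$ is still undefined. By recurrence, there are $y$ and $n$ such that $y,R^ny\in A$ and one of $y,\dots,R^{n-1}y$ is in $B$. Choose the missing values at these distinct nodes so that $\kappa(R^ny,y)\notin K'$. This is possible by varying one of them within its coset of $\ker\pi$. Extend the values to small disjoint clopen neighbourhoods that do not exhaust $B$. The same conclusion then holds on a neighbourhood of $y$.

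After all stages, define $k$ on the remaining nodes using a fixed section of $\pi$. Every positive subset of $P$ is comeagre in some $A$, and so has a value outside each $K'$. As before, the value set of a homogeneous subset must then be all of $K$.

The formulas, cocycles and groups computed by the decision procedure are the same under both interpretations. Hence so are its answers. ∎
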